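\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\side}{\operatorname{side}}
\newcommand{\Tree}{\mathsf{Tree}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\lD}{\underline{D}^m}
\newcommand{\res}{\mathbin{\llcorner}}
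\numberwithin{equation}{section}

\begin{document}

\title[Multiscale analysis of $m$-rectifiable measures]{Multiscale analysis of $m$-rectifiable measures: a traveling salesman theorem for parameterized surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75. Secondary 26B35, 30L10, 42B99}
\keywords{Rectifiable measures, Lipschitz images, Jones beta numbers, traveling salesman theorem, corona decompositions, quasisymmetric maps}

\begin{abstract}
A measure on $\RR^n$ is $m$-rectifiable if it is carried by countably many Lipschitz images of $[0,1]^m$. P.~Jones conjectured that a density-normalized square function of beta numbers detects this property, and Badger and Schul confirmed this for $m=1$. For all $1\leq m<n$, we prove that such a square function is finite almost everywhere for every $m$-rectifiable Radon measure, including measures singular to Hausdorff measure. The converse fails when $m\geq2$, and we determine exactly what the square function does detect. Together with positive lower density, it characterizes the measures carried by images of maps $f$ for which $u\mapsto\sup_v|f(v)-f(u)|/|v-u|$ lies in $L^m([0,1]^m)$, or equivalently, by Lipschitz images of quasisymmetric cubes of finite volume. These results follow from a two-sided traveling salesman theorem for arbitrary compact sets. The main tool is a multiscale approximation of an arbitrary Lipschitz image by Lipschitz graphs of bounded total area.
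\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Following Federer, a Radon measure $\mu$ on $\RR^n$ is \emph{$m$-rectifiable} if countably many Lipschitz images of $[0,1]^m$ cover $\mu$-almost all of $\RR^n$. It is \emph{purely $m$-unrectifiable} if every such image is $\mu$-null. When $\mu\ll\Haus^m$, these notions are well understood through densities, tangents and square functions; see \cite{Mattila,Tolsa,AT}. Without absolute continuity, a rectifiable measure may fail to be flat at every location and scale \cite{GKS}. Around 2000, P.~Jones conjectured that rectifiability is nevertheless governed by a square function, in which the deviation from flatness at each scale is divided by the density ratio at that scale. For $m=1$, Badger and Schul proved necessity in \cite{BS1} and a full characterization in \cite{BS2}. Their proofs rest on the traveling salesman theorem of Jones \cite{Jones} and Okikiolu \cite{Ok}, and they point to the lack of a comparable theory of parameterized surfaces as the obstacle when $m\geq2$.

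In this paper we develop such a theory. We prove the necessary half of Jones' conjecture in every dimension and codimension, and we find the class of parameterized surfaces for which both halves hold. For $m=1$ this is the class of rectifiable curves. For $m\geq2$ it is larger than the class of Lipschitz images, and an example shows that the enlargement is unavoidable. In particular, we do not obtain a pointwise characterization of Federer's class itself. That problem remains open (see \cite{Badger}).

\subsection{Surfaces of finite energy}

\begin{definition}
For a continuous map $f$ from $[0,1]^m$ to a metric space, put
\[
Lf(u)=\sup_{v\neq u}\frac{\dist(f(v),f(u))}{|v-u|},\qquad \En(f)=\int_{[0,1]^m}Lf(u)^m\,du.
\]
A \emph{surface of finite energy} is a set $f([0,1]^m)\subseteq\RR^n$ with $\En(f)<\infty$.
\end{definition}

The function $Lf$ is lower semicontinuous. It is one of Calder\'on's maximal functions (see \cite{DVS}), and $m$ is the exponent for which the integral is invariant under dilations of the domain. Lipschitz maps have finite energy. By Morrey's inequality and the maximal theorem, so do continuous $W^{1,p}$ maps with $p>m$.

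Every cube $I\subseteq[0,1]^m$ satisfies $\diam f(I)\leq2\diam I\cdot\inf_ILf$. Hence, if $\En(f)<\infty$, then
\begin{equation}\label{e:area}
(\diam f(I))^m\lesssim\int_I(Lf)^m,\qquad \Haus^m(f(A))\lesssim\int_A(Lf)^m\quad\text{for Borel }A.
\end{equation}
So for $m=1$ the surfaces of finite energy are exactly the rectifiable curves. Moreover, $f$ is Lipschitz on each set $\{Lf\leq j\}$. Thus a measure $\mu\ll\Haus^m$ is carried by countably many surfaces of finite energy if and only if it is $m$-rectifiable.

\subsection{Traveling salesman theorems in higher dimensions}

David and Semmes \cite{DS} related square sums of beta numbers to rectifiability for Ahlfors regular sets. Azzam and Schul \cite{AS} proved a traveling salesman theorem for sets with a lower bound on Hausdorff content. Villa \cite{Villa} connected their sum to the area of topologically stable surfaces, and Hyde \cite{Hyde} extended this to subsets of such surfaces with no lower regularity. Hyde's theorem is the closest predecessor of Theorem \ref{t:tst} below. The surfaces in \cite{Villa,Hyde} are not parameterized, and they must be nondegenerate in every ball. A Lipschitz image need not be nondegenerate anywhere, so those theorems give no estimate for it.

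Sufficient conditions for a parameterization are given in \cite{Pajot,DT,BK,BS3}, and Reifenberg theorems for general measures in \cite{ENV}. In the other direction, Jones \cite{Jones88} decomposed a Lipschitz map into bi-Lipschitz pieces and a remainder whose image has small Hausdorff content. A singular rectifiable measure may live entirely on the image of the remainder. Tangents of Lipschitz and Sobolev images are studied in \cite{BKV}. To our knowledge, no traveling salesman estimate for general Lipschitz images was known for any $m\geq2$.

\subsection{Conventions}

Fix integers $1\leq m<n$. A \emph{plane} is an $m$-dimensional affine subspace $V$ of $\RR^n$. We denote the orthogonal projection onto $V$ by $\pi_V$, and the operator norm of the linear part of $\pi_V-\pi_{V'}$ by $\angle(V,V')$. Balls $B(x,r)$ are closed and balls $U(x,r)$ are open. We write $\Delta$ for the half open dyadic cubes in $\RR^n$, $\Delta_1$ for those of side at most 1, $3Q$ for the concentric triple of $Q$, and $d_Q=\diam Q$. The lower density of $\mu$ is $\lD(\mu,x)=\liminf_{r\downarrow0}r^{-m}\mu(B(x,r))$. Unless otherwise indicated, constants depend only on $n$. This includes those implicit in $\lesssim$, $\sim$ and the phrase ``boundedly many''.

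\section{Main results and organization of the paper}

For a plane $V$, let $\cW(V)$ be the family of maximal dyadic cubes $W$ with $\dist(W,V)\geq d_W$. These \emph{Whitney cubes} partition $\RR^n\setminus V$, and $d_W\leq\dist(y,V)\leq4d_W$ for $y\in W$. For a set $A$ and a measure $\mu$, put
\[
\Omega(A,V)=\sum_{\substack{W\in\cW(V)\\ W\cap A\neq\emptyset}}d_W^{m+2},\qquad
\Omega(\mu,V)=\sum_{W\in\cW(V)}d_W^2\min\{\mu(W),d_W^m\}.
\]
For $Q\in\Delta$, define
\[
\beta(E,Q)^2=\inf_V\frac{\Omega(E\cap3Q,V)}{d_Q^{m+2}},\qquad
\beta(\mu,Q)^2=\inf_V\frac{\Omega(\mu\res3Q,V)}{d_Q^{m+2}}.
\]
If $\mu(B(x,r))\lesssim r^m$ for all balls, then $\Omega(\mu,V)\sim\int\dist(y,V)^2\,d\mu(y)$, so $\beta(\mu,Q)$ is comparable to the $L^2$ beta number of David and Semmes. In general, the truncation keeps the heavy parts of $\mu$ from hiding the light parts. In \cite{BS2}, a maximum over nearby cubes serves the same purpose.

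A ball of radius $r$ meets $\lesssim(r/t)^m$ Whitney cubes of diameter $t\leq r$. Therefore
\begin{equation}\label{e:basic}
\begin{gathered}
\sup_{y\in A}\dist(y,V)\leq4\,\Omega(A,V)^{1/(m+2)},\\
\Omega(\mu\res A,V)\leq\Omega(A,V)\lesssim(\diam A)^{m+2}\quad\text{if $V$ meets $A$}.
\end{gathered}
\end{equation}
In particular, both beta numbers are $\lesssim1$. The \emph{density-normalized Jones function} is
\[
J(\mu,x)=\sum_{Q\in\Delta_1}\beta(\mu,Q)^2\,\frac{d_Q^m}{\mu(Q)}\,\chi_Q(x),
\]
where $0/0=0$ and $1/0=\infty$.

\begin{maintheorem}[the decomposition identified by the Jones function]\label{t:big}
Let $\mu$ be a Radon measure on $\RR^n$ and let
\[
G=\{x\in\RR^n:\lD(\mu,x)>0\text{ and }J(\mu,x)<\infty\}.
\]
Then $\mu\res G$ is carried by countably many surfaces of finite energy, and $\mu(\Sigma\setminus G)=0$ for every surface $\Sigma$ of finite energy.
\end{maintheorem}

When $m=1$, this is the decomposition found in \cite{BS2}, described by a different Jones function. We also obtain estimates for the classical numbers
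\begin{align*}
\beta_\infty(E,3Q)&=\inf_V\sup_{y\in E\cap3Q}\frac{\dist(y,V)}{\diam3Q},\\
\beta_2(\mu,3Q)^2&=\inf_V\int_{3Q}\Big(\frac{\dist(y,V)}{\diam3Q}\Big)^2\frac{d\mu(y)}{\mu(3Q)},
\end{align*}
which are taken to be $0$ if $E\cap 3Q=\emptyset$ or $\mu(3Q)=0$, respectively.

\begin{maincor}[necessary conditions for $m$-rectifiability]\label{c:nec}
If $\mu$ is an $m$-rectifiable Radon measure on $\RR^n$, then $J(\mu,x)<\infty$ at $\mu$-a.e.\ $x$. If $p>m$ and $p\geq2$, then also
\begin{equation}\label{e:Jp}
\sum_{Q\in\Delta_1}\beta_2(\mu,3Q)^p\,\frac{d_Q^m}{\mu(Q)}\,\chi_Q(x)<\infty\quad\text{at $\mu$-a.e.\ }x.
\end{equation}
\end{maincor}

For example, a doubling measure with support $\RR^n$ has $\beta_2(\mu,3Q)$ bounded below. If it is $m$-rectifiable, then $\int_0^1r^{m-1}\mu(B(x,r))^{-1}\,dr<\infty$ almost everywhere. Such measures exist, even with dimension exactly $m$ \cite{BS3,Badger}.

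We deduce these results from a theorem about sets. Define
\[
S(E)=(\diam E)^m+\sum_{Q\in\Delta}\beta(E,Q)^2d_Q^m.
\]

\begin{maintheorem}[traveling salesman theorem for parameterized surfaces]\label{t:tst}
For every nonempty compact set $E\subseteq\RR^n$,
\[
S(E)\sim\inf\{\En(f):f:[0,1]^m\to\RR^n\text{ is continuous and }E\subseteq f([0,1]^m)\}.
\]
Moreover, $\sum_{Q\in\Delta}\beta_\infty(E,3Q)^pd_Q^m\lesssim_pS(E)$ whenever $p>m$ and $p\geq2$.
\end{maintheorem}

The case $m=1$, $p=2$ contains the Jones--Okikiolu estimate for curves. Theorem \ref{t:tst} also shows that $S(\Phi(E))\lesssim L^mS(E)$ for every $L$-Lipschitz map $\Phi:\RR^n\to\RR^n$. So, up to constants, $S(E)$ depends only on the metric of $E$.

There is an equivalent description in terms of area. Given a homeomorphism $\omega$ of $[0,\infty)$, an \emph{$\omega$-quasicube} is a metric space $X=([0,1]^m,\rho)$ such that $\rho(u,v)\leq\omega(|u-v|/|u-w|)\,\rho(u,w)$ for all distinct $u,v,w$.

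\begin{maintheorem}[quasisymmetric cubes]\label{t:qs}
If $X$ is an $\omega$-quasicube and $g:X\to\RR^n$ is $1$-Lipschitz, then $S(g(X))\lesssim_\omega\Haus^m(X)$. Conversely, there is $\omega$, depending only on $n$, such that every compact $E\subseteq\RR^n$ with $0<S(E)<\infty$ lies in a $1$-Lipschitz image of an $\omega$-quasicube $X$ with $\Haus^m(X)\lesssim S(E)$.
\end{maintheorem}

The necessary conditions above all come from the following structure theorem, whose essential case is that of a Lipschitz map. There is no exceptional set in it.

\begin{maintheorem}[approximation by Lipschitz graphs]\label{t:scaffold}
Let $\Sigma=f([0,1]^m)\subseteq\RR^n$ with $0<\En(f)<\infty$. There are countably many rotated $C$-Lipschitz graphs $\Gamma_i$ over $m$-dimensional cubes of side $r_i$ such that $\sum_ir_i^m\lesssim\En(f)$, and such that every ball $B(y,r)$ with $y\in\Sigma$ and $0<r\leq\diam\Sigma$ meets some $\Gamma_i$ with $r_i\geq r$.
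\end{maintheorem}

Surfaces of finite energy cannot be replaced by Lipschitz images in Theorem \ref{t:big} or Theorem \ref{t:tst}.

\begin{proposition}\label{p:example}
For $m\geq2$, there is a compact set $K\subseteq\RR^{m+1}$ with $S(K)<\infty$ that supports a purely $m$-unrectifiable probability measure.
\end{proposition}

The set $K$ is a variant of a Cantor set in \cite[\S1]{BS3}. As reported there, Alberti and Cs\"ornyei showed that the latter set is not contained in a Lipschitz image of $\RR^2$. We include a short proof of the version for measures.

\subsection{Organization}
In \S\ref{s:scaffold}, we state Proposition \ref{p:key}, a traveling salesman estimate for a Lipschitz family of curves, and obtain Theorem \ref{t:scaffold} by applying it $m$ times. The two halves of Theorem \ref{t:tst} are proved in \S\S\ref{s:nec} and \ref{s:suf}. We pass to measures in \S\ref{s:meas} and to quasicubes in \S\ref{s:qs}. The proof of Proposition \ref{p:key} occupies \S\S\ref{s:draw1} and \ref{s:draw2}, which can be read on their own. The appendix contains the proofs of an elementary lemma and of Proposition \ref{p:example}.

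\section{Lipschitz images, one direction at a time}\label{s:scaffold}

A Lipschitz map on a cube is a Lipschitz family of curves. The next proposition says that the family can be approximated, at all scales, by families of curves that advance at unit speed in a fixed direction.

\begin{proposition}\label{p:key}
Let $h:[0,1]^{m-1}\times[0,1]\to\RR^N$ be $L$-Lipschitz. There are $C=C(L,m,N)$ and countably many axis-parallel cubes $K_i\subseteq\RR^m$ of side $r_i$, unit vectors $e_i\in\RR^N$, and $C$-Lipschitz maps $g_i:\RR^m\to e_i^\perp$ such that $\sum_ir_i^m\leq C$ and the following holds. For every $(z,t)$ and every $0<r\leq1$, there is $i$ with $r_i\geq r$ such that, with $s=\langle h(z,t),e_i\rangle$,
\[
(z,s)\in K_i\quad\text{and}\quad|h(z,t)-se_i-g_i(z,s)|\leq Cr.
\]
\end{proposition}

\begin{definition}
Let $0\leq k\leq m$. A \emph{patch of rank $k$, size $r$ and constant $L$} is the image under an isometry of $\RR^n$ of a set $\{(u_1,\dots,u_k,h(u)):u\in[0,r]^m\}$, where $h:\RR^m\to\RR^{n-k}$ is $L$-Lipschitz. A countable family of patches $\Gamma_i$ of sizes $r_i$ is a \emph{scaffold for $A$ below $r_0$} if, for all $y\in A$ and $0<r\leq r_0$, some $i$ satisfies $r_i\geq r$ and $\dist(y,\Gamma_i)\leq r$. Its \emph{cost} is $\sum_ir_i^m$.
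\end{definition}

Suppose that we only know $\dist(y,\Gamma_i)\leq Mr$, for some fixed $M\geq1$. Then we may \emph{enlarge} the patches by replacing $[0,r_i]^m$ with $[0,Mr_i]^m$. This gives a scaffold below $Mr_0$ and multiplies the cost by $M^m$.

\begin{proof}[Proof of Theorem \ref{t:scaffold}]
We need a scaffold of rank $m$ for $\Sigma$ below $\diam\Sigma$, with constant $\lesssim1$ and cost $\lesssim\En(f)$.

We first find one of rank $0$ by Lipschitz truncation. Let $\lambda^m=2\En(f)$ and $F_j=\{Lf\leq2^j\lambda\}$ for $j\geq0$. These sets are closed and nonempty. In particular, $\diam\Sigma\leq2\sqrt m\,\lambda$. Let $f_j$ be a $2^j\lambda$-Lipschitz extension of $f|_{F_j}$ to $\RR^m$. Put $\mathcal I_0=\{[0,1]^m\}$. For $j\geq1$, let $\mathcal I_j$ consist of the maximal closed dyadic subcubes of $[0,1]^m$ that miss $F_{j-1}$. If $I\in\mathcal I_j$, then $f_j(I)$ is a patch of rank $0$, size $2^j\lambda\side I$ and constant $1$. The total cost is
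\[
\lambda^m+\sum_{j\geq1}(2^j\lambda)^m\,|\{Lf>2^{j-1}\lambda\}|\lesssim\En(f).
\]
Fix $u\in[0,1]^m$ and $0<r\leq\lambda$. Let $s_j=2^j\lambda\side I_j$ for some $I_j\in\mathcal I_j$ containing $u$, and let $s_j=0$ if there is no such cube. Since $s_0=\lambda$ and $s_j\to0$, there is $j$ with $s_j\geq r>s_{j+1}$. Either $u\in F_j$, or the parent of $I_{j+1}$ meets $F_j$. Comparing $u$ with a nearest point of $F_j$, we get
\[
|f(u)-f_j(u)|\leq2^{j+1}\lambda\dist(u,F_j)\leq2\sqrt m\,s_{j+1}\leq2\sqrt m\,r.
\]
Enlarging by $2\sqrt m$ gives the scaffold of rank $0$.

Next consider a patch $\Gamma$ of rank $k<m$, size $1$ and constant $L$, given by a map $h$. Write $u=(z,t)$, so that $u_1,\dots,u_k$ are coordinates of $z$. Apply Proposition \ref{p:key} to $h$, and set
\[
\Gamma_i=\{(z_1,\dots,z_k,\,se_i+g_i(z,s)):(z,s)\in K_i\}.
\]
Rotate $\RR^{n-k}$ so that $e_i$ is its first basis vector, move $s$ to position $k+1$ among the parameters, and translate. This exhibits $\Gamma_i$ as a patch of rank $k+1$ and size $r_i$. After enlargement, the $\Gamma_i$ form a scaffold for $\Gamma$ below $1$. By scaling, a patch of rank $k$ and size $r$ has a scaffold of rank $k+1$ below $r$, with constant $C(L,n)$ and cost at most $C(L,n)r^m$.

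Given a scaffold of rank $k$ for $\Sigma$, replace each patch by such a scaffold and enlarge by $2$. By the triangle inequality, the result is a scaffold of rank $k+1$ for $\Sigma$. After $m$ steps we are done.
\end{proof}

We record three standard tools for the next two sections. First, let $E\subseteq\RR^n$ be compact with $\diam E>0$. By \cite[Theorem 2.1]{KRS} with ratio $1/4$, there are nested finite partitions $\cD_0=\{E\},\cD_1,\dots$ of $E$ into \emph{cells} $R$, with centers $x_R\in R$, such that
\begin{equation}\label{e:cells}
E\cap U(x_R,\ell(R)/8)\subseteq R\subseteq B(x_R,\ell(R)),\qquad\ell(R)=10\cdot4^{-k}\diam E\quad(R\in\cD_k).
\end{equation}
Cells of different generations are regarded as distinct, and $P\subseteq R$ means that $P$ is $R$ or a descendant of $R$. Disjoint cells satisfy $|x_P-x_R|\geq\max\{\ell(P),\ell(R)\}/8$.

Second, a union of two Lipschitz graphs is Ahlfors regular and has big pieces of Lipschitz graphs. So the following is a special case of the main theorem of \cite{DS}.

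\begin{theorem}[David and Semmes]\label{t:DS}
Let $F$ be the union of two $L$-Lipschitz graphs, each over an entire plane, and let
\[
\gamma_F(y,r)=\min_Vr^{-m-1}\int_{F\cap B(y,r)}\dist(z,V)\,d\Haus^m(z).
\]
Then $\int_0^s\int_{F\cap B(x,s)}\gamma_F(y,r)^2\,d\Haus^m(y)\,\frac{dr}{r}\lesssim_Ls^m$ for all $x\in\RR^n$ and $s>0$.
\end{theorem}

The third tool is proved in the appendix.

\begin{lemma}\label{l:span}
Suppose that $Y\subseteq B(x,r)$ is not contained in the $\kappa r$-neighborhood of any $(m-1)$-dimensional affine subspace. If every point of $Y$ is within $\tau r$ of each of the planes $V$ and $V'$, then $|\pi_Vz-\pi_{V'}z|\lesssim_\kappa\tau(r+|z-x|)$ for all $z\in\RR^n$.
\end{lemma}

\section{Necessity: $E\subseteq f([0,1]^m)$ implies $S(E)\lesssim\En(f)$}\label{s:nec}

In this section $\En(f)<\infty$, and $E\subseteq f([0,1]^m)$ is compact with $\diam E>0$. A \emph{tree} is a family of cells with a largest member, its \emph{top}, that contains every cell lying between one of its members and the top.

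\begin{lemma}[corona decomposition]\label{l:corona}
The cells of $E$ can be partitioned into trees whose tops $T$ satisfy $\sum_T\ell(T)^m\lesssim\En(f)$. Each tree has a $C$-Lipschitz graph $\Gamma$ over an entire plane such that $\dist(x_R,\Gamma)\leq2\ell(R)$ for all $R$ in the tree.
\end{lemma}

\begin{proof}
Take $\Gamma_i$ and $r_i$ from Theorem \ref{t:scaffold}, and extend each $\Gamma_i$ to an entire graph $\widetilde\Gamma_i$. The first top is $E$. Given a top $T$, choose $i=i(T)$ with $r_i\geq\ell(T)/32$ and $\dist(x_T,\Gamma_i)\leq\ell(T)/32$. The maximal cells $P\subseteq T$ with $\dist(x_P,\widetilde\Gamma_i)>2\ell(P)$ become new tops. The cells in $T$ that lie in none of them form the tree of $T$.

Every point of a new top $P$ is at distance greater than $\ell(P)$ from $\widetilde\Gamma_i$. So no top inside $P$ uses the index $i$ again, and the tops with a given index $i$ are pairwise disjoint. Their balls $U(x_T,\ell(T)/16)$ are then disjoint, and each contains a part of $\Gamma_i$ of measure $\gtrsim\ell(T)^m$. Hence $\sum_{i(T)=i}\ell(T)^m\lesssim\Haus^m(\Gamma_i)\lesssim r_i^m$.
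\end{proof}

\begin{lemma}\label{l:planes}
There are planes $V_R$ and numbers $0\leq b_R\lesssim1$, indexed by the cells, such that $\sum_Rb_R^2\ell(R)^m\lesssim\En(f)$ and
\begin{equation}\label{e:chain}
\dist(y,V_R)\lesssim\sum_{P\ni y,\ \ell(P)\leq\ell(R)}b_P\,\ell(P)\qquad\text{for all }y\in E\cap B(x_R,2\ell(R)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma_R$ be the graph of the tree containing $R$, and let $A_R=\Gamma_R\cap B(x_R,3\ell(R))$. Then $\Haus^m(A_R)\sim\ell(R)^m$. Choose $V_R$ to minimize $\int_{A_R}\dist(z,V_R)\,d\Haus^m(z)$. Call cells $P$ and $R$ \emph{adjacent} if their generations differ by at most one and $|x_P-x_R|\leq3\max\{\ell(P),\ell(R)\}$. In that case $A_P\cup A_R\subseteq B(x_P,24\ell(P))$. Put
\[
\gamma(P,R)=\gamma_{\Gamma_P\cup\Gamma_R}(x_P,24\ell(P))\lesssim1,\qquad b_P=\max\{\gamma(P,R):R\text{ adjacent to }P\}.
\]

Let $V$ attain $\gamma(P,R)$. By minimality of $V_P$ and Chebyshev's inequality, a subset $Y$ of $A_P$ with at least half of its measure lies within $Cb_P\ell(P)$ of both $V$ and $V_P$. The part of $A_P$ within $\kappa\ell(P)$ of an $(m-1)$-dimensional affine subspace has measure $\lesssim\kappa\ell(P)^m$, as one sees by projecting to the base of $\Gamma_P$. So Lemma \ref{l:span} applies to $Y$, $V$ and $V_P$. In the same way it applies to $V$ and $V_R$. Thus, for $y\in P$,
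\[
|\dist(y,V_P)-\dist(y,V_R)|\lesssim b_P\ell(P)\quad\text{and}\quad\dist(y,V_P)\lesssim\ell(P).
\]
To get \eqref{e:chain}, pass from $R$ to the cell of the same generation that contains $y$, and then telescope along the smaller cells containing $y$.

Fix two trees, possibly equal, with tops $T$ and $T'$, and let $\lambda=\min\{\ell(T),\ell(T')\}$. Consider the adjacent pairs $(P,R)$ with $P$ in the first tree and $R$ in the second. These cells have size at most $4\lambda$ and lie in one ball of radius $C\lambda$. With $F=\Gamma_T\cup\Gamma_{T'}$, we have $\gamma(P,R)\lesssim\gamma_F(y,r)$ for $y\in A_P$ and $27\ell(P)\leq r\leq54\ell(P)$. These sets of pairs $(y,r)$ have bounded overlap. By Theorem \ref{t:DS}, the sum of $\gamma(P,R)^2\ell(P)^m$ over our pairs is $\lesssim\lambda^m$.

Suppose that such a pair exists and that, say, $\ell(T)\leq\ell(T')$. Then the tree of $T'$ contains a cell of size $\ell(T)$ or $4\ell(T)$ within $C\ell(T)$ of $x_T$, namely $R$ or one of its ancestors. So each $T$ is the smaller top for boundedly many $T'$. Therefore $\sum_Pb_P^2\ell(P)^m\lesssim\sum_T\ell(T)^m\lesssim\En(f)$.
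\end{proof}

\begin{proposition}\label{p:nec}
We have $S(E)\lesssim\En(f)$. If $p>m$ and $p\geq2$, then we also have $\sum_{Q\in\Delta}\beta_\infty(E,3Q)^pd_Q^m\lesssim_p\En(f)$.
\end{proposition}

\begin{proof}
By \eqref{e:basic} and \eqref{e:area}, the cubes with $3d_Q>\ell(E)$ contribute geometric series bounded by a multiple of $(\diam E)^m\lesssim\En(f)$. For any other $Q$ such that $3Q$ meets $E$, there is a cell $R$ with $\ell(R)\sim d_Q$ and
\[
E\cap3Q\subseteq E_R:=E\cap B(x_R,2\ell(R)).
\]
Each $R$ is used boundedly many times. Let $\cD(R)$ be the family of cells $P$ that meet $E_R$ and have $\ell(P)\leq\ell(R)$. A given $P$ belongs to $\cD(R)$ for boundedly many $R$ of each generation.

Fix $R$. In each $W\in\cW(V_R)$ that meets $E_R$, pick $y_W\in W\cap E_R$. Let $t_W=\dist(y_W,V_R)\sim d_W$ and $O_W=V_R\cap B(y_W,2t_W)$. Since $b_P\lesssim1$, for a small constant $c$ the terms with $\ell(P)\leq ct_W$ in \eqref{e:chain} at $y_W$ can be absorbed by the left side. The remaining cells satisfy $O_W\subseteq B(x_P,C\ell(P))$. Hence $t_W\lesssim\Theta$ on $O_W$, where
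\[
\Theta=\sum_{P\in\cD(R)}b_P\,\ell(P)\,\chi_{B(x_P,C\ell(P))}.
\]
A point lies in $O_W$ for boundedly many $W$ of each size, so $\sum_Wt_W^2\chi_{O_W}\lesssim\Theta^2$. Integrating over $V_R$ and using the Cauchy--Schwarz inequality, we find
\[
\Omega(E_R,V_R)\lesssim\int_{V_R}\Theta^2\,d\Haus^m\lesssim\ell(R)\sum_{P\in\cD(R)}b_P^2\,\ell(P)^{m+1}.
\]
Therefore $\sum_R\ell(R)^{-2}\,\Omega(E_R,V_R)\lesssim\sum_Pb_P^2\ell(P)^m\lesssim\En(f)$. This proves the first claim.

For the second, fix $m<s<p$. By \eqref{e:chain}, H\"older's inequality and $b_P^p\lesssim_p b_P^2$,
\[
\sup_{y\in E_R}\Big(\frac{\dist(y,V_R)}{\ell(R)}\Big)^p\ell(R)^m\lesssim_p\sum_{P\in\cD(R)}b_P^2\,\ell(P)^m\Big(\frac{\ell(P)}{\ell(R)}\Big)^{s-m}.
\]
Now sum over $R$.
\end{proof}

\section{Sufficiency: $S(E)<\infty$ implies $E$ lies in a surface of finite energy}\label{s:suf}

Let $E$ be compact with $0<S(E)<\infty$. We prove the following.

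\begin{proposition}\label{p:suf}
There is a continuous map $f:[0,1]^m\to\RR^n$ with $E\subseteq f([0,1]^m)$ and $\En(f)\lesssim S(E)$.
\end{proposition}

We first cut $E$ into pieces that embed in $\RR^m$, and then nest the embeddings. In the first step, the control of tilting by orthogonality follows David and Semmes \cite{DS}. The separate treatment of cells that look lower dimensional is in the spirit of \cite{ENV,Hyde}.

\subsection{Rough, thin and flat cells}
Each ball $B(x_R,100\ell(R))$ lies in $3Q$ for some $Q\in\Delta$ with $d_Q\sim\ell(R)$, and each $Q$ is needed boundedly many times. So we can choose planes $V_R$ and numbers $\beta_R>0$ with
\begin{equation}\label{e:betaR}
\Omega\big(E\cap B(x_R,100\ell(R)),V_R\big)\leq\beta_R^2\ell(R)^{m+2},\qquad\sum_R\beta_R^2\ell(R)^m\lesssim S(E).
\end{equation}
Let $\eta=\frac12(1+64^m)^{-1}$, and let $\varepsilon=\varepsilon(n)>0$ be small. The implicit constants in Lemmas \ref{l:flat} and \ref{l:tilt} and in their proofs do not depend on $\varepsilon$.

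A cell $R$ is \emph{rough} if $\beta_R>\varepsilon$. It is \emph{thin} if it is not rough and there are a plane $V$ and a finite partition of $R$ into cells $P\subseteq R$ such that
\begin{equation}\label{e:thin}
\dist(x_P,V)\leq\ell(P)/100\ \text{ for all }P,\qquad\sum_P\ell(P)^m\leq\eta\,\ell(R)^m.
\end{equation}
All other cells are \emph{flat}.

\begin{lemma}\label{l:flat}
There is $b_0=b_0(n)>0$ with the following property. If $R$ is flat, $0<b\leq b_0$, and $\Omega(R,V)$ and $\Omega(R,V')$ are at most $b^2\ell(R)^{m+2}$, then
\[
|\pi_Vz-\pi_{V'}z|\lesssim b\,(\ell(R)+|z-x_R|)\quad\text{for all }z\in\RR^n.
\]
In particular, $\angle(V,V')\lesssim b$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(R)$ and $d(y)=\max\{\dist(y,V),\dist(y,V')\}$. Let $\tau$ be a power of $4$ in $[Mb,4Mb)$, where $M$ is a large constant chosen before $b_0$. Partition $R$ into the maximal cells $P\subseteq R$ such that $\ell(P)=\tau\ell$ or $\sup_Pd>\ell(P)/400$. By \eqref{e:basic}, $R$ itself is not such a cell if $b_0$ is small. Looking at the parent of $P$, we see that $d\leq\ell(P)/100$ on each $P$.

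If $\ell(P)>\tau\ell$, then $P$ meets a Whitney cube of $V$ or $V'$ of diameter $\sim\ell(P)$. Each Whitney cube arises boundedly many times. For $M$ large, it follows that
\[
\sum_{\ell(P)>\tau\ell}\ell(P)^m\leq(\tau\ell)^{-2}\sum_{\ell(P)>\tau\ell}\ell(P)^{m+2}\leq CM^{-2}\ell^m\leq\frac\eta2\,\ell^m.
\]
Since $R$ is flat, \eqref{e:thin} fails. So the set $Y$ of centers of the cells with $\ell(P)=\tau\ell$ has at least $\eta\tau^{-m}/2$ points. These points lie within $\tau\ell/100$ of both planes, and their projections to $V$ are $\tau\ell/10$-separated. If $Y$ were within $\kappa\ell$ of an $(m-1)$-dimensional affine subspace, then counting the projections would give $\#Y\lesssim(\kappa+\tau)\tau^{-m}$. This is impossible when $\kappa$ and $b_0$ are small. Now apply Lemma \ref{l:span}.
\end{proof}

\subsection{The stopping time}
To each cell $T$ we attach a family $\Next(T)$ of disjoint strict descendants.
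\begin{itemize}
\item If $T$ is rough, $\Next(T)$ consists of the children of $T$.
\item If $T$ is thin, $\Next(T)$ is a partition as in \eqref{e:thin}.
\item If $T$ is flat, $\Next(T)$ consists of the maximal cells $P\subseteq T$ that are not flat or have $\angle(V_P,V_T)>1/10$. The cells in $T$ that lie in none of these form $\Tree(T)$.
\end{itemize}
Put $T^\circ=T\setminus\bigcup\Next(T)$ and $Z_T=T^\circ\cup\{x_P:P\in\Next(T)\}$. By \eqref{e:cells},
\begin{equation}\label{e:sep}
|y-x_P|\geq\ell(P)/8\quad\text{for }P\in\Next(T)\text{ and }y\in Z_T\setminus\{x_P\}.
\end{equation}

Let $T$ be flat and write $\pi=\pi_{V_T}$. We claim that
\begin{equation}\label{e:cone}
|\pi y-\pi y'|\geq\tfrac12|y-y'|\quad\text{if }y\in R\in\Tree(T),\ y'\in T,\ |y-y'|\geq\ell(R)/32.
\end{equation}
Indeed, let $R'$ be the smallest cell with $R\subseteq R'\subseteq T$ and $|y-y'|\leq2\ell(R')$. Then $|y-y'|\geq\ell(R')/32$. By \eqref{e:basic}, both points are within $4\varepsilon^{2/(m+2)}\ell(R')$ of $V_{R'}$. Since $\angle(V_{R'},V_T)\leq1/10$, the claim follows for small $\varepsilon$.

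The parent of each $P\in\Next(T)$ is in $\Tree(T)$, and points of $T^\circ$ lie in arbitrarily small cells of $\Tree(T)$. So by \eqref{e:sep}, the inequality in \eqref{e:cone} holds for all $y,y'\in Z_T$. In particular, the discs $U_P=V_T\cap U(\pi x_P,\ell(P)/32)$, $P\in\Next(T)$, are disjoint. They lie in a disc of radius $2\ell(T)$, whence
\begin{equation}\label{e:flatpack}
\sum_{P\in\Next(T)}\ell(P)^m\leq64^m\ell(T)^m\quad\text{if $T$ is flat}.
\end{equation}

For every cell $T$, there is a map
\begin{equation}\label{e:embed}
p_T:Z_T\to B(0,\ell(T))\subseteq\RR^m\quad\text{with}\quad|p_Ty-p_Ty'|\geq c_0|y-y'|,
\end{equation}
where $c_0=c_0(n)\in(0,1/2]$. If $T$ is flat, use $\pi$ and identify $(V_T,\pi x_T)$ with $(\RR^m,0)$. If $T$ is thin, use the projection onto the plane in \eqref{e:thin} in the same way, together with \eqref{e:sep}. If $T$ is rough, then $Z_T$ has boundedly many points, and we space them evenly along a diameter of the ball.

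\begin{lemma}\label{l:tilt}
If $T$ is flat, then
\[
\sum_{P\in\Next(T),\ P\text{ flat}}\ell(P)^m\lesssim\sum_{R\in\Tree(T)}\beta_R^2\ell(R)^m.
\]
\end{lemma}

\begin{proof}
Identify $V_T$ with $\RR^m$ and write $u_R=\pi x_R$. For $R\in\Tree(T)$, the plane $V_R$ is the graph of an affine map $a_R:\RR^m\to\RR^{n-m}$ with $\angle(V_R,V_T)\leq\|\nabla a_R\|\leq1$, and $a_T=0$. Let $\cT_k$ consist of the members of $\Tree(T)$ that are $k$ generations below $T$. By \eqref{e:cone}, the points $u_R$, $R\in\cT_k$, are $\ell(R)/16$-separated. So there are smooth functions $\varphi_R\geq0$, supported in $B(u_R,3\ell(R))$, with $|\nabla^j\varphi_R|\lesssim\ell(R)^{-j}$ for $j\leq2$ and
\[
\sum_{R\in\cT_k}\varphi_R=1\quad\text{on }O_k:=\bigcup_{R\in\cT_k}B(u_R,2\ell(R)).
\]
If $R\in\cT_k$ and $k\geq1$, then the support of $\varphi_R$ lies in $O_{k-1}$.

For $P,R\in\Tree(T)$, say that $P$ is \emph{close to} $R$ if $\ell(P)\in\{\ell(R),4\ell(R)\}$ and $|u_P-u_R|\leq15\ell(R)$. Let $\alpha_R\leq\varepsilon$ be the largest $\beta_P$ among such $P$. By \eqref{e:cone}, closeness implies $|x_P-x_R|\leq30\ell(R)$, so $R\subseteq B(x_P,100\ell(P))$. Lemma \ref{l:flat}, applied at the points $(u,a_R(u))$, gives
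\begin{equation}\label{e:affine}
|a_P-a_R|\lesssim\alpha_R\ell(R)\quad\text{on }B(u_R,3\ell(R)).
\end{equation}
For $R\in\cT_k$ with $k\geq1$, define
\[
w_R=\varphi_R\sum_{P\in\cT_{k-1}}\varphi_P\,(a_R-a_P),\qquad g_0=0,\qquad g_k=g_{k-1}+\sum_{R\in\cT_k}w_R.
\]
Since $a_R-a_P$ is affine, \eqref{e:affine} gives $|\nabla^jw_R|\lesssim\alpha_R\ell(R)^{1-j}$ for $j\leq2$. By induction, $w_R=\varphi_R(a_R-g_{k-1})$, and $g_k=\sum_{R\in\cT_k}\varphi_Ra_R$ on $O_k$. Consequently,
\begin{equation}\label{e:gclose}
|g_k-a_R|\lesssim\varepsilon\ell(R)\quad\text{on }B(u_R,2\ell(R)),\quad\text{for }R\in\cT_j,\ j\leq k.
\end{equation}

If $\ell(P)\leq\ell(R)$, then integration by parts gives
\[
\Big|\int\nabla w_R\cdot\nabla w_P\Big|\lesssim\int|\nabla^2w_R|\,|w_P|\lesssim(\alpha_R^2+\alpha_P^2)\,\frac{\ell(P)}{\ell(R)}\,\ell(P)^m,
\]
and the integral vanishes unless the supports meet. For fixed $R$, the relevant $P$ of one generation have $\sum\ell(P)^m\lesssim\ell(R)^m$. For fixed $P$, there are boundedly many relevant $R$ in each generation. Summing the geometric series, we get
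\begin{equation}\label{e:ortho}
\int|\nabla g_k|^2\lesssim\sum_{R\in\Tree(T)}\alpha_R^2\ell(R)^m\lesssim\sum_{R\in\Tree(T)}\beta_R^2\ell(R)^m\quad\text{for all }k.
\end{equation}

Let $P\in\Next(T)$ be flat, with parent $R\in\cT_j$. Then $\angle(V_P,V_T)>1/10$, while $\angle(V_P,V_R)\lesssim\varepsilon$ by Lemma \ref{l:flat} applied to $P$. So $\|\nabla a_R\|\geq1/20$. For $k\geq j$, \eqref{e:gclose} and the divergence theorem show that the mean of $\nabla g_k$ over $U_P$ is within $C\varepsilon$ of $\nabla a_R$. Hence $\int_{U_P}|\nabla g_k|^2\gtrsim\ell(P)^m$. The discs $U_P$ are disjoint, so the lemma follows from \eqref{e:ortho} on letting $k\to\infty$.
\end{proof}

Define $\Top_0=\{E\}$ and $\Top_{j+1}=\bigcup_{T\in\Top_j}\Next(T)$. We claim that
\begin{equation}\label{e:tops}
\sum_{j\geq0}\sum_{T\in\Top_j}\ell(T)^m\lesssim S(E).
\end{equation}
Fix $k$. Let $\mathsf r$, $\mathsf t$ and $\mathsf f$ be the sums of $\ell(T)^m$ over the rough, thin and flat members of $\Top_0\cup\dots\cup\Top_k$. They are finite by \eqref{e:thin} and \eqref{e:flatpack}. By \eqref{e:betaR}, $\mathsf r\lesssim S(E)$, and so the children of rough tops also contribute $\lesssim S(E)$. The trees of distinct flat tops are disjoint. Sorting the tops by the type of their predecessor and using Lemma \ref{l:tilt}, \eqref{e:thin} and \eqref{e:flatpack}, we obtain
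\[
\mathsf f\leq CS(E)+\eta\,\mathsf t,\qquad \mathsf t\leq CS(E)+\eta\,\mathsf t+64^m\,\mathsf f.
\]
Thus $\mathsf t\leq C'S(E)+\mathsf t/2$ by the choice of $\eta$, and \eqref{e:tops} follows.

\subsection{Drawing the surface}\label{ss:surface}
Let $\Lambda=128/c_0$. To each $T\in\Top_j$ we assign a ball $B_T=B(c_T,r_T)\subseteq\RR^m$ of radius $r_T=\Lambda^{-j}\ell(T)$. Start with $c_E=0$. Given $c_T$, put
\[
\iota_T=c_T+\tfrac14\Lambda^{-j}p_T,\qquad c_P=\iota_T(x_P)\quad\text{for }P\in\Next(T).
\]
By \eqref{e:sep} and \eqref{e:embed}, $|\iota_Ty-c_P|\geq4r_P$ for $y\in Z_T\setminus\{x_P\}$. So the balls $B_P$, $P\in\Next(T)$, are pairwise disjoint and miss $\iota_T(T^\circ)$. All of these sets lie in the concentric ball $\frac13B_T$. Define
\[
\phi_T=x_P-x_T\ \text{ on }B_P,\qquad\phi_T(\iota_Ty)=y-x_T\ \text{ for }y\in T^\circ,\qquad\phi_T=0\ \text{ outside }B_T.
\]
The same separation estimate and \eqref{e:embed} show that $\phi_T$ is $C\Lambda^j$-Lipschitz. Extend it to $\RR^m$ by Kirszbraun's theorem, and compose with the nearest point projection onto $B(0,\ell(T))$. Then
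\begin{equation}\label{e:bump}
\phi_T=0\text{ outside }B_T,\qquad|\phi_T|\leq\ell(T),\qquad\phi_T\text{ is $C\Lambda^j$-Lipschitz}\qquad(T\in\Top_j).
\end{equation}

For a finite set $A\subseteq\RR^m$ with at least two points, let $j(A)$ be the least $j$ such that $A$ is not contained in $\frac34B_T$ for any $T\in\Top_j$.

\begin{lemma}\label{l:osc}
Let $(\phi_T)$ be any maps satisfying \eqref{e:bump}, and let $\Phi_i=\sum_{T\in\Top_i}\phi_T$. Then $\Phi_i$ is $C\Lambda^i$-Lipschitz, and
\[
\diam\Phi_i(A)\lesssim4^{-|i-j(A)|}\Lambda^{j(A)}\diam A.
\]
\end{lemma}

\begin{proof}
The balls $B_T$, $T\in\Top_i$, are disjoint. This gives the Lipschitz bound, and hence the estimate for $i\leq j:=j(A)$. Suppose that $i>j$ and $\Phi_i(u)\neq0$ for some $u\in A$. Then $u\in B_P\subseteq\frac13B_T$ for some $P\in\Top_i$ and $T\in\Top_j$ with $P\subseteq T$. Since $A\not\subseteq\frac34B_T$, we have $r_T\leq4\diam A$. Thus
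\[
|\Phi_i(u)|\leq\ell(P)\leq4^{j-i}\ell(T)\leq4^{j-i+1}\Lambda^j\diam A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:suf}]
Let $f=x_E+\sum_i\Phi_i$ on the cube $I_0=[-\ell(E),\ell(E)]^m$. The series converges uniformly, because $|\Phi_i|\leq4^{-i}\ell(E)$.

Let $y\in E$. If $y\in T^\circ$ for some top $T$, then the series telescopes at $\iota_Ty$, and $f(\iota_Ty)=y$. Otherwise $y$ lies in a top $T_j\in\Top_j$ for every $j$. At the common point of the balls $B_{T_j}$, the value of $f$ is $\lim_jx_{T_j}=y$. Hence $E\subseteq f(I_0)$.

Let $N(u)$ be the number of balls $B_T$ that contain $u$. Then $j(\{u,v\})\leq N(u)$ for all $v\neq u$. By Lemma \ref{l:osc}, $Lf\lesssim\Lambda^N$. Finally, by \eqref{e:tops},
\begin{equation}\label{e:N}
\int_{I_0}\Lambda^{mN}\leq|I_0|+\sum_j\sum_{T\in\Top_j}\Lambda^{m(j+1)}|B_T|\lesssim\sum_j\sum_{T\in\Top_j}\ell(T)^m\lesssim S(E).
\end{equation}
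Rescaling $I_0$ to $[0,1]^m$ does not change the energy.
\end{proof}

\section{Proof of Theorems \ref{t:big} and \ref{t:tst}}\label{s:meas}

Theorem \ref{t:tst} is trivial if $E$ is a point. Otherwise it follows from Propositions \ref{p:nec} and \ref{p:suf}. The passage to measures follows the pattern of \cite{BS1,BS2}.

\begin{proof}[Proof of Theorem \ref{t:big}]
\emph{Necessity.} Let $\Sigma$ be a surface of finite energy. We may assume that $\diam\Sigma>0$. With $\Gamma_i$ as in Theorem \ref{t:scaffold}, the measure $\nu=\sum_i\Haus^m\res\Gamma_i$ is finite, and $\nu(B(x,r))\gtrsim r^m$ for $x\in\Sigma$ and $r\leq\diam\Sigma$. At $\mu$-a.e.\ $x$, the ratio $\nu(B(x,r))/\mu(B(x,r))$ has a finite limit as $r\downarrow0$ \cite[Theorem 2.12]{Mattila}. Hence $\lD(\mu,x)>0$ at $\mu$-a.e.\ $x\in\Sigma$.

Let $Q\in\Delta_1$ meet $\Sigma$. Let $\widehat Q$ be its ancestor a fixed number of generations up, so that $3\widehat Q$ contains the $10d_Q$-neighborhood of $Q$. Put
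\[
\xi_Q=d_Q^{-2}\int_{3Q}\dist(y,\Sigma)^2\,d\mu(y).
\]
Since $\dist(y,\Sigma)\leq3d_Q$ on $3Q$, the function $\sum_Qd_Q^{-2}\dist(y,\Sigma)^2\chi_{3Q}(y)$ is bounded. It also has bounded support. So $\sum_Q\xi_Q<\infty$. We claim that
\begin{equation}\label{e:settomeas}
\beta(\mu,Q)^2d_Q^m\lesssim\beta(\Sigma,\widehat Q)^2d_Q^m+\xi_Q.
\end{equation}
Fix a plane $V$. If some point of $Q\cap\Sigma$ is at distance greater than $d_Q$ from $V$, then
\[
\beta(\mu,Q)^2d_Q^{m+2}\lesssim d_Q^{m+2}\lesssim\Omega(\Sigma\cap3\widehat Q,V).
\]
Otherwise, every $W\in\cW(V)$ that meets $3Q$ has $d_W\leq4d_Q$. If $\dist(W,\Sigma)<d_W/2$, then a Whitney cube of comparable size, within distance $d_W$ of $W$, meets $\Sigma\cap3\widehat Q$. If $\dist(W,\Sigma)\geq d_W/2$, then $d_W^2\mu(W\cap3Q)\leq4\int_{W\cap3Q}\dist(y,\Sigma)^2\,d\mu$. So in this case
\[
\Omega(\mu\res3Q,V)\lesssim\Omega(\Sigma\cap3\widehat Q,V)+d_Q^2\xi_Q.
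\]
Taking the infimum over $V$ proves \eqref{e:settomeas}. By Theorem \ref{t:tst},
\[
\int_\Sigma J(\mu,x)\,d\mu(x)\leq\sum_{Q\in\Delta_1,\ Q\cap\Sigma\neq\emptyset}\beta(\mu,Q)^2d_Q^m\lesssim S(\Sigma)+\sum_Q\xi_Q<\infty.
\]
Thus $\mu(\Sigma\setminus G)=0$.

\emph{Sufficiency.} The set $G$ is the union, over integers $N\geq1$, of the Borel sets
\[
A_N=\{x\in B(0,N):J(\mu,x)\leq N\text{ and }\mu(B(x,r))\geq r^m/N\text{ for all }0<r\leq1\}.
\]
At $\mu$-a.e.\ $x\in A_N$, martingale convergence gives $\mu(A_N\cap Q)/\mu(Q)\to1$ as the dyadic cubes $Q\ni x$ shrink. By inner regularity, $\mu$-almost all of $A_N$ is therefore covered by countably many compact sets $E\subseteq A_N$ of the following kind: for some $\theta>0$, we have $\mu(A_N\cap Q)\geq\theta\mu(Q)>0$ whenever $Q\in\Delta_1$ meets $E$. For such a set,
\begin{equation}\label{e:localize}
\theta\sum_{Q\in\Delta_1,\ Q\cap E\neq\emptyset}\beta(\mu,Q)^2d_Q^m\leq\int_{A_N}J(\mu,x)\,d\mu(x)<\infty.
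\end{equation}
By Theorem \ref{t:tst}, it suffices to show that $S(E)<\infty$.

The cubes with $d_Q>1/10$ contribute a finite amount, by \eqref{e:basic}. Let $d_Q\leq1/10$ and suppose that $3Q$ meets $E$. Choose $Q'\in\Delta_1$ meeting $E\cap3Q$ with $4d_Q<\side Q'\leq8d_Q$. Then $3Q'$ contains the $d_Q$-neighborhood of $3Q$. Fix a plane $V$. For $y\in(E\cap3Q)\setminus V$, let $t_y=\min\{\dist(y,V)/2,d_Q\}$. The ball $B(y,t_y)\subseteq3Q'$ has mass at least $t_y^m/N$. It meets boundedly many Whitney cubes, all of diameter $\sim\dist(y,V)$. So one of them contributes $\gtrsim t_y^{m+2}/N$ to $\Omega(\mu\res3Q',V)$.

If $t_y=d_Q$ for some $y$, we use $\beta(E,Q)\lesssim1$. If not, we pick one $y$ in each Whitney cube that meets $E\cap3Q$ and add up the contributions, each of which is counted boundedly many times. In both cases $\beta(E,Q)^2d_Q^{m+2}\lesssim N\,\Omega(\mu\res3Q',V)$. Hence $\beta(E,Q)^2\lesssim N\beta(\mu,Q')^2$. Each $Q'$ is used boundedly many times, so \eqref{e:localize} gives $S(E)<\infty$.
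\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nec}]
Lipschitz images have finite energy, so the first claim follows from Theorem \ref{t:big}. Because the lower density is positive almost everywhere, it suffices to prove \eqref{e:Jp} on each set
\[
A=\{x\in\Sigma:\mu(B(x,r))\geq r^m/N\text{ for all }0<r\leq1\},
\]
where $\Sigma$ is a Lipschitz image. If $Q\in\Delta_1$ meets $A$, then $\mu(3Q)\gtrsim d_Q^m/N$. For $y\in3Q$, the points of $\Sigma$ nearest to $y$ lie in $3\widehat Q$. Therefore
\[
\beta_2(\mu,3Q)^2\lesssim\beta_\infty(\Sigma,3\widehat Q)^2+Nd_Q^{-m}\xi_Q.
\]
Since $\beta_2\leq1$ and $p\geq2$, this gives $\beta_2(\mu,3Q)^pd_Q^m\lesssim_p\beta_\infty(\Sigma,3\widehat Q)^pd_Q^m+N\xi_Q$. The right side is summable by Theorem \ref{t:tst}. So the sum in \eqref{e:Jp} is $\mu$-integrable over $A$.
\end{proof}

\section{Variations for quasisymmetric cubes}\label{s:qs}

The first half of the next proof is a length--volume argument of a kind that is classical for quasisymmetric maps; compare \cite{Vaisala}.

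\begin{proof}[Proof of Theorem \ref{t:qs}]
Let $X=([0,1]^m,\rho)$ be an $\omega$-quasicube with $\Haus^m(X)<\infty$. If $m=1$, parameterize $X$ with constant speed and apply Theorem \ref{t:tst}. Let $m\geq2$. It suffices to show that the identity map $\mathrm{id}:[0,1]^m\to X$ has $\En(\mathrm{id})\lesssim_\omega\Haus^m(X)$.

For a closed dyadic cube $I\subseteq[0,1]^m$, let $s(I)=\diam_\rho I/\side I$. Given $u\neq v$, choose $I\ni u$ with $\side I\sim|u-v|$, and $w\in I$ with $|u-w|\geq\side I/2$. Quasisymmetry gives $\rho(u,v)\lesssim_\omega\diam_\rho I$. So $L(\mathrm{id})(u)\lesssim_\omega\sup_{I\ni u}s(I)$.

Quasisymmetry also shows that opposite faces of $I$ are at $\rho$-distance at least $c\diam_\rho I$, where $c=c(\omega,m)>0$. Let $F_1,\dots,F_m$ be the faces through one vertex of $I$. The map $u\mapsto(\dist_\rho(u,F_i))_{i=1}^m$ is $\sqrt m$-Lipschitz on $X$. By the Poincar\'e--Miranda theorem, it maps $I$ onto a superset of $[0,c\diam_\rho I]^m$. Hence $(\diam_\rho I)^m\lesssim_\omega\Haus^m_\rho(I)$.

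Let $s_k=\sum_{\side I=2^{-k}}s(I)\chi_I$. We have shown that $\int s_k^m\lesssim_\omega\Haus^m(X)$. If $\side I\geq2^{-k}$, then each row of subcubes of side $2^{-k}$ joins two opposite faces of $I$. Averaging the triangle inequality over parallel rows gives $s(I)\lesssim_\omega|I|^{-1}\int_Is_k$. The dyadic maximal theorem in $L^m$ and monotone convergence now give $\int(\sup_{I\ni u}s(I))^m\,du\lesssim_\omega\Haus^m(X)$, as required.

For the converse, we use the notation of \S\ref{ss:surface}. Fix a Lipschitz function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,3/4]$ and to $0$ on $[1,\infty)$. For $T\in\Top_j$, let
\[
\psi_T(u)=\Lambda^j\zeta(|u-c_T|/r_T)\,(u-c_T).
\]
These maps satisfy \eqref{e:bump}. Put $\Psi_i=\sum_{T\in\Top_i}\psi_T$, and define a metric on $I_0$ by
\[
\rho(u,v)=|u-v|+\sum_i|\Psi_i(u)-\Psi_i(v)|.
\]
Then $\rho(u,v)\sim\Lambda^{j(\{u,v\})}|u-v|$. The upper bound is Lemma \ref{l:osc}. The lower bound comes from the term $i=j(\{u,v\})-1$, or from the first term if $j(\{u,v\})=0$. Let $X=(I_0,\rho)$. By Lemma \ref{l:osc}, the map $f:X\to\RR^n$ is $C$-Lipschitz. Also $L(\mathrm{id})\lesssim\Lambda^N$, so $\Haus^m(X)\lesssim S(E)$ by \eqref{e:area} and \eqref{e:N}.

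Finally, let $u,v,w$ be distinct, $t=|u-v|/|u-w|$ and $j=j(\{u,v,w\})$. Since $j\leq j(\{u,w\})$, we have $\Lambda^j|u-w|\lesssim\rho(u,w)$. The two estimates in Lemma \ref{l:osc} give
\[
|\Psi_i(u)-\Psi_i(v)|\lesssim\min\{\Lambda^{i-j}t,\ 4^{-|i-j|}(1+t)\}\,\rho(u,w).
\]
So, after identifying $I_0$ with $[0,1]^m$, the space $X$ is an $\omega$-quasicube with
\[
\omega(t)=C\sum_{k\in\mathbb Z}\min\{\Lambda^kt,\,4^{-|k|}(1+t)\}.
\]
Multiplying $\rho$ by a constant makes $f$ $1$-Lipschitz.
\end{proof}

\section{Drawing Lipschitz graphs I: description of the graphs}\label{s:draw1}

It remains to prove Proposition \ref{p:key}. For a single curve, the gains in length between successive inscribed polygons telescope; this is the basis of Okikiolu's argument \cite{Ok}. For a family of curves, we must refine the parameter $z$ together with the polygons, and freezing $z$ would create a new error at every scale. We average over $z$ instead. The chords then add exactly, and the telescoping survives.

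\subsection{Boxes}
Let $\sigma=2^{-10}$. Dividing $h$ by a constant only changes $C$ in Proposition \ref{p:key}. So we may assume that $h$ is $\sigma$-Lipschitz for the sup norm on its domain. Extend $h$ to $1\leq t\leq2$ by $h(z,t)=h(z,1)+\frac32(t-1)e_0$, where $e_0$ is a fixed unit vector. The extension is still $\sigma$-Lipschitz in $z$, and $\iint|\partial_th|\leq2$.

For a closed dyadic cube $I\subseteq[0,1]^{m-1}$ of side $r$, let $h_I(t)$ be the mean of $h(\cdot,t)$ over $I$. Then
\begin{equation}\label{e:avg}
|h_I(t)-h(z,t)|\leq\sigma r\quad(z\in I),\qquad|h_I(t)-h_{I'}(t)|\leq\sigma r\quad(I'\subseteq I).
\end{equation}
When $m=1$, the cube of generation $k$ is a point, with nominal side $2^{-k}$ and measure $1$.

We construct \emph{boxes} $R=I\times H$, where $H$ is a closed interval and $r(R):=\side I$, so that
\begin{equation}\label{e:box}
r(R)\leq\diam h_I(H)\leq2r(R).
\end{equation}
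The box of generation $0$ is $[0,1]^{m-1}\times[0,2]$. Let $R=I\times H$ be a box, let $r=r(R)$, and let $I'$ be a dyadic child of $I$. By \eqref{e:avg}, $\diam h_{I'}(H)>r/2$. Moving from left to right, cut off intervals of $H$ on which the image of $h_{I'}$ has diameter exactly $r/2$. Stop when the image of the remainder has smaller diameter, and join the remainder to the last interval. This gives finitely many intervals $H'$. The boxes $I'\times H'$, for all $I'$, are the \emph{children} of $R$, and they satisfy \eqref{e:box}.

Two boxes of the same generation are \emph{neighbors} if they have the same cube $I$ and consecutive intervals. A box has at most two neighbors. The \emph{chord} of $R=I\times[a,b]$ is
\[
v(R)=\iint_R\partial_th=r(R)^{m-1}\big(h_I(b)-h_I(a)\big).
\]
It is the sum of the chords of the children of $R$, and $|v(R)|\leq2r(R)^m$.

\subsection{Trees}
For $|e|\leq1$, let $q_e(w)=|w|-\langle w,e\rangle$. This function is nonnegative, subadditive, positively homogeneous and $2$-Lipschitz. A box $R=I\times H$ is \emph{$e$-monotone} if
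\[
q_e\big(h_I(t)-h_I(s)\big)\leq r(R)/50\quad\text{for all }s\leq t\text{ in }H.
\]

We partition the boxes into trees. The first top is the box of generation $0$. Given a top $R_0=I_0\times H_0$, choose a unit vector $e$ with $q_e(v(R_0))=0$. Call a box $R\subseteq R_0$ \emph{good} if $R$ and all of its neighbors contained in $R_0$ are $e$-monotone. The tree $\cT$ of $R_0$ is the smallest family that contains $R_0$ and the children of each of its good members. The members of $\cT$ that are not good are its \emph{leaves}. The children of the leaves become new tops. Every box belongs to exactly one tree.

\begin{lemma}\label{l:cone}
If $(z,t)\in R\in\cT$ and $t'\in H_0$, then
\[
|h(z,t')-h(z,t)|\leq2|\langle h(z,t')-h(z,t),e\rangle|+5r(R).
\]
\end{lemma}

\begin{proof}
Let $R_0\supseteq\dots\supseteq R_k=R$ be the chain of ancestors of $R$ in $\cT$. Let $H_j^*$ be the union of the intervals of $R_j$ and of its neighbors contained in $R_0$. Thus $H_0^*=H_0$. Let $j\leq k$ be the largest index with $t'\in H_j^*$, and write $r=r(R_j)$. Let $a\leq b$ be the points $t,t'$ in increasing order, and let $w=h(z,b)-h(z,a)$. The interval $[a,b]$ is covered by the intervals of $R_j$ and at most one neighbor. If $j=k$, then $|w|\leq5r$ by \eqref{e:avg} and \eqref{e:box}.

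Suppose that $j<k$. Then $R_j$ is good, so
\[
q_e\big(h(z,s')-h(z,s)\big)\leq\tfrac{2}{50}r+4\sigma r\leq\tfrac1{20}r\quad\text{for all }a\leq s\leq s'\leq b.
\]
Since $t'\in H_0\setminus H_{j+1}^*$, the interval $[a,b]$ contains the whole interval of a neighbor of $R_{j+1}$. Hence it contains points $s\leq s'$ with $|h(z,s')-h(z,s)|\geq(1-2\sigma)r/2\geq\frac9{20}r$. Splitting $[a,b]$ at $s$ and $s'$, we find
\[
\langle w,e\rangle\geq\tfrac9{20}r-\tfrac3{20}r\geq q_e(w).
\]
Therefore $|w|=\langle w,e\rangle+q_e(w)\leq2\langle w,e\rangle$.
\end{proof}

\subsection{The graph of a tree}\label{ss:graph}
For $p=(z,t)\in R_0$, let
\[
\Pi(p)=(z,\langle h(p),e\rangle)\in\RR^m,\qquad \tau(p)=\inf\{r(R):p\in R\in\cT\}.
\]
The set $\Pi(R_0)$ lies in an axis-parallel cube $K$ of side $3r(R_0)$. If $p'=(z',t')\in R_0$, then Lemma \ref{l:cone} and the bound $|h(z,t')-h(z',t')|\leq\sigma|z-z'|$ give
\begin{equation}\label{e:almostlip}
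|h(p)-h(p')|\leq3|\Pi(p)-\Pi(p')|+5\tau(p).
\end{equation}
Let $h^1,\dots,h^{N-1}$ be the components of $h$ along an orthonormal basis of $e^\perp$. Define $g:\RR^m\to e^\perp$ by its components
\[
g^l(x)=\inf_{p\in R_0}\big[h^l(p)+5\tau(p)+3|x-\Pi(p)|\big].
\]
Each $g^l$ is $3$-Lipschitz. By \eqref{e:almostlip}, $h^l(p)\leq g^l(\Pi(p))\leq h^l(p)+5\tau(p)$ on $R_0$. Thus
\[
|h(p)-\langle h(p),e\rangle e-g(\Pi(p))|\leq5\sqrt N\,r(R)\quad\text{whenever }p\in R\in\cT.
\]

Take one triple $(K,e,g)$ for each tree. Given $p$ and $0<r\leq1$, choose a box $R\ni p$ with $r\leq r(R)<2r$. The triple of the tree containing $R$ has the approximation property in Proposition \ref{p:key}. So it only remains to prove that
\begin{equation}\label{e:goal}
\sum_{R_0\text{ a top}}r(R_0)^m\lesssim1.
\end{equation}

\section{Drawing Lipschitz graphs II: area estimates}\label{s:draw2}

\subsection{Gain in chord length}
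For a box $R$, let $\mathsf{Ch}_j(R)$ be its descendants $j$ generations down. Put
\[
\delta(R)=\sum_{R'\in\mathsf{Ch}_1(R)}|v(R')|-|v(R)|,\qquad\delta^*(R)=\sum_{R'\in\mathsf{Ch}_{10}(R)}|v(R')|-|v(R)|.
\]
Both are nonnegative. The sum of $|v(R)|$ over any one generation is at most $\iint|\partial_th|\leq2$. Also, $\delta^*(R)$ is the sum of $\delta$ over $\mathsf{Ch}_0(R)\cup\dots\cup\mathsf{Ch}_9(R)$. Hence
\begin{equation}\label{e:budget}
\sum_R\delta(R)\leq2,\qquad\sum_R\delta^*(R)\leq20.
\end{equation}
Because chords add, for all $|e|\leq1$ we have
\begin{equation}\label{e:tele}
\begin{aligned}
\sum_{R'\in\mathsf{Ch}_1(R)}q_e(v(R'))&=q_e(v(R))+\delta(R),\\
\sum_{R'\in\mathsf{Ch}_{10}(R)}q_e(v(R'))&=q_e(v(R))+\delta^*(R).
\end{aligned}
\end{equation}

\begin{lemma}\label{l:detect}
Every box satisfies $r(R)^m\leq2(|v(R)|+\delta^*(R))$. If $R$ is not $e$-monotone, then $r(R)^m\leq200(q_e(v(R))+\delta^*(R))$.
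\end{lemma}

\begin{proof}
Let $R=I\times H$, $r=r(R)$, $|e|\leq1$, and $s\leq t$ in $H$. Fix a dyadic cube $I'\subseteq I$ of side $\sigma r$. The members of $\mathsf{Ch}_{10}(R)$ over $I'$ give a partition of $H$. Let $s'$ and $t'$ be the last partition points with $s'\leq s$ and $t'\leq t$. By \eqref{e:avg} and \eqref{e:box}, $|h_{I'}(s')-h_I(s)|\leq3\sigma r$, and likewise for $t$. By subadditivity, the sum of $q_e(v(R'))$ over these members is at least
\[
|I'|\,q_e\big(h_{I'}(t')-h_{I'}(s')\big)\geq|I'|\big(q_e(h_I(t)-h_I(s))-12\sigma r\big).
\]
Summing over $I'$ and using \eqref{e:tele}, we get
\[
r^{m-1}\big(q_e(h_I(t)-h_I(s))-12\sigma r\big)\leq q_e(v(R))+\delta^*(R).
\]
The first claim follows by taking $e=0$ and using \eqref{e:box}. The second follows because $1/50-12\sigma>1/200$.
\end{proof}

\subsection{Proof of \eqref{e:goal}}
Fix a tree $\cT$ with top $R_0$ and direction $e$. Let $\cT^*$ consist of the members of $\cT$ and their neighbors contained in $R_0$. Let $\cN$ be the set of boxes in $\cT^*$ that are not $e$-monotone.

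Suppose that $R'\in\cT^*\setminus\{R_0\}$. Then $R'$ equals or neighbors some $R\in\cT\setminus\{R_0\}$, and the parent of $R$ is a good member of $\cT$. The parent of $R'$ equals or neighbors the parent of $R$. So it is an $e$-monotone member of $\cT^*$. By induction, every strict ancestor of $R'$ in $R_0$ belongs to $\cT^*\setminus\cN$. In particular, no member of $\cN$ descends from another.

Take a finite subset of $\cN$, and sum the first identity in \eqref{e:tele} over the set of strict ancestors of its members in $R_0$. The sum telescopes. Since $q_e\geq0$ and $q_e(v(R_0))=0$, exhausting $\cN$ yields
\[
\sum_{R\in\cN}q_e(v(R))\leq\sum_{R\in\cT^*}\delta(R).
\]
Every leaf of $\cT$ equals or neighbors a member of $\cN$. So by Lemma \ref{l:detect},
\[
\sum_{R\text{ a leaf of }\cT}r(R)^m\leq3\sum_{R\in\cN}r(R)^m\leq600\sum_{R\in\cT^*}\big(\delta(R)+\delta^*(R)\big).
\]
A box belongs to $\cT^*$ for at most three trees $\cT$. By \eqref{e:budget}, the sum of $r(R)^m$ over the leaves of all trees is therefore bounded by an absolute constant.

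Every top except the first is a child of a leaf. For a leaf $R$, Lemma \ref{l:detect} gives
\[
\sum_{R'\in\mathsf{Ch}_1(R)}r(R')^m\leq2\sum_{R'\in\mathsf{Ch}_1(R)}\big(|v(R')|+\delta^*(R')\big)\leq4r(R)^m+2\delta(R)+2\sum_{R'\in\mathsf{Ch}_1(R)}\delta^*(R').
\]
Summing over all leaves and using \eqref{e:budget} again, we obtain \eqref{e:goal}. This completes the proof of Proposition \ref{p:key}. \qed

\appendix
\section{Proof of Lemma \ref{l:span} and Proposition \ref{p:example}}

\begin{proof}[Proof of Lemma \ref{l:span}]
We may assume that $r=1$. Choose $y_0,\dots,y_m\in Y$ so that each point after the first is at distance at least $\kappa$ from the affine span of its predecessors. Let $V_0$ be the plane that they span. A unit vector parallel to $V_0$ is a combination of the vectors $y_j-y_0$ with coefficients $\lesssim_\kappa1$. So its component orthogonal to $V$ is $\lesssim_\kappa\tau$. Since $V_0$ and $V$ have the same dimension, $\angle(V_0,V)\lesssim_\kappa\tau$. Also $|\pi_{V_0}y_0-\pi_Vy_0|\leq\tau$. Hence $|\pi_{V_0}z-\pi_Vz|\lesssim_\kappa\tau(1+|z-x|)$. The same holds for $V'$.
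\end{proof}

\begin{proof}[Proof of Proposition \ref{p:example}]
Let $M=2^{m+1}$ and $r_k=M^{-k}/(k+1)$. The cube of generation $0$ is $[0,1]^{m+1}$. Divide each cube of generation $k$ into a grid of $M^{m+1}$ equal subcubes. Keep the $(M/2)^{m+1}=M^m$ subcubes whose grid indices are all even, and shrink them about their centers to side $r_{k+1}$. Distinct cubes of generation $k$ are at least $r_k$ apart. Let $K$ be the limit set, and let $\mu$ give mass $M^{-mk}$ to each cube of generation $k$. By \eqref{e:basic},
\[
S(K)\lesssim\sum_kM^{mk}r_k^m=\sum_k(k+1)^{-m}<\infty.
\]

Every Lipschitz image of $[0,1]^m$ lies in the image $\Sigma$ of a $1$-Lipschitz map $f:\RR^m\to\RR^{m+1}$ that takes a constant value far from $K$ outside some ball. For a cube $Q$ of generation $k$, let
\[
O_Q=\{u\in\RR^m:\dist(f(u),Q)<r_k/2\},\qquad w_Q=\mu(Q\cap\Sigma)\leq M^{-mk}.
\]
The sets $O_{Q'}$ of the children $Q'$ of $Q$ are disjoint, and $O_Q$ contains the $r_k/4$-neighborhood of their union. If $w_Q>0$, then this union is nonempty, and the Brunn--Minkowski inequality gives
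\[
|O_Q|^{1/m}\geq\Big(\sum_{Q'}|O_{Q'}|\Big)^{1/m}+c\,r_k.
\]
Multiply by $w_Q^{1-1/m}$, which is at least $M^kw_Q$, and use H\"older's inequality with $w_Q=\sum_{Q'}w_{Q'}$. This gives
\[
|O_Q|^{1/m}w_Q^{1-1/m}\geq\sum_{Q'}|O_{Q'}|^{1/m}w_{Q'}^{1-1/m}+\frac{c\,w_Q}{k+1},
\]
which also holds when $w_Q=0$. Summing over all cubes and generations, we get
\[
c\,\mu(\Sigma)\sum_{k\geq0}\frac1{k+1}\leq|O_{[0,1]^{m+1}}|^{1/m}<\infty.
\]
Hence $\mu(\Sigma)=0$.
\end{proof}

\end{document}
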